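\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\TM}{{\mathbb T}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[All gaps for monotone potentials]{Monotone sections and the dry ten martini problem for monotone quasiperiodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the dry ten martini problem for semibounded monotone potentials: at every irrational frequency, all gaps with labels in $\ZM+\alpha\ZM$ are open as soon as the sampling function takes infinitely many values. Step functions can have collapsed gaps. We also determine exactly which monotone potentials have Cantor spectrum.
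\end{abstract}

\maketitle

\section{Introduction}

The ten martini problem, settled in \cite{aj}, asks whether the almost Mathieu operator has Cantor spectrum at every irrational frequency. Its dry form asks that each gap permitted by gap labelling be open. The dry form has been established for the almost Mathieu operator \cite{ayz,bf}, for an open class of analytic potentials \cite{lxz}, and for Sturmian potentials \cite{bbl}. Here we solve it for monotone potentials.

Let $\alpha$ be irrational and let $f:(0,1)\to\RM$ be nondecreasing. We normalize $f$ to be right-continuous, extend it periodically, and consider
\begin{equation}\label{eq:H}
(H(x)\psi)(n)=\psi(n-1)+\psi(n+1)+f(x+n\alpha)\psi(n)
\end{equation}
on $\ell^2(\ZM)$. Write $\Sigma$ for the almost sure spectrum and $N$ for the integrated density of states. For $k\in\ZM\setminus\{0\}$, the \emph{gap with label $k$} is \emph{open} if $N=\{k\alpha\}$ on an interval of positive length, and \emph{collapsed} otherwise. If $f$ is bounded and its discontinuities lie in $\ZM+\alpha\ZM$, the gap labelling theorem permits no other gaps \cite{bbg,df}. The following special case of our main result covers, for instance, the sawtooth $f(x)=\lambda x$ at every coupling.

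\begin{theorem}\label{th:simple}
If $f\in C([0,1])$ is nondecreasing and not constant, then all gaps are open for every irrational $\alpha$.
\end{theorem}

Gaps for monotone potentials were discovered by Kachkovskiy, Parnovski and Shterenberg \cite{kps}. They deduced Cantor spectrum from the localization theorem of \cite{jk2}, which requires an arithmetic condition on $\alpha$. Jitomirskaya and Stoiber \cite{js} reached all irrational $\alpha$ by finding gaps of size $c/q$ in the periodic approximants. They assume that $f$ is semibounded, that $f(x')-f(x)\geq\gamma(x'-x)$ for $x<x'$ with some $\gamma>0$, that $\log(1+|f|)$ is integrable, and that $(f+i)^{-1}$ is H\"older. A weakening of the second condition is announced there. Their method produces a gap in each interval without identifying its label, and they raise the possibility that some gaps are closed.

The results on individual gaps that we know of are perturbative. For Diophantine frequencies and large coupling, it is shown in \cite{kpsgeneric} that all gaps are open for generic sawtooth-type $f$, in any dimension. In dimension one, it is also shown there that a given gap opens once the coupling exceeds a threshold depending on the label.

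We now state the full result. It has no assumption on continuity, strict monotonicity, growth or frequency.

\begin{theorem}\label{th:main}
Let $f$ be nondecreasing and bounded from below or from above, let $\alpha\notin\mathbb Q$ and $k\ne0$. The gap with label $k$ is open in each of the following cases:
\begin{enumerate}
\item[(a)] $f$ takes more than $|k|$ values;
\item[(b)] two discontinuities of the periodic function $f$ differ by $\alpha$ modulo $1$.
\end{enumerate}
In particular, if $f$ takes infinitely many values, then all these gaps are open.
\end{theorem}

Case (b) includes $f=\lambda\mathbf 1_{[1-\alpha,1)}$, so we also get a new proof of the theorem of Band, Beckus and Loewy \cite{bbl}. Condition (a) is optimal for every frequency and every label.

\begin{theorem}\label{th:sharp}
Let $\alpha\notin\mathbb Q$, $k\neq0$ and $v_1<\dots<v_{|k|}$. There are $0=\beta_0<\dots<\beta_{|k|}=1$ such that the gap with label $k$ is collapsed for the function equal to $v_j$ on $[\beta_{j-1},\beta_j)$.
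\end{theorem}

For the ten martini problem itself we obtain a complete answer. By a Cantor set we mean a closed nowhere dense set without isolated points, possibly unbounded.

\begin{theorem}\label{th:cantor}
Let $f:(0,1)\to\RM$ be nondecreasing and $\alpha\notin\mathbb Q$. Then $\Sigma$ is a Cantor set if and only if $f$ is neither constant nor onto $\RM$.
\end{theorem}

For step functions this rests on a formula for the measure of the spectrum. Let $df_c$ be the non-atomic part of the Stieltjes measure $df$ on $(0,1)$, and let $\mu_x$ be the spectral measure of $H(x)$ at $\delta_0$.

\begin{theorem}\label{th:measure}
Let $f$ be bounded, nondecreasing and not constant, with finitely many discontinuities. For every $\alpha\notin\mathbb Q$,
\[
\int_0^1\mu_x\,df_c(x)=\mathbf 1_\Sigma(E)\,dE .
\]
In particular $|\Sigma|=f(1-)-f(0+)-\sum_{0<\beta<1}\bigl(f(\beta+)-f(\beta-)\bigr)$.
\end{theorem}

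\begin{remark}
\begin{enumerate}
\item The identity $|\Sigma|=f(1-)-f(0+)$ was proved in \cite{kpsgeneric} for sawtooth-type $f$, Diophantine frequencies and large coupling.
\item For two-valued step functions, $|\Sigma|=0$ was proved in \cite{dl} for almost every position of the jump, and for every position when $\alpha$ has bounded type. The general case is raised in \cite{dlq}. Our argument covers all nonconstant step functions, monotone or not (Remark~\ref{rem:step}).
\item If $f$ has jumps outside $\ZM+\alpha\ZM$, gap labelling permits further labels. We do not decide which of those occur.
\item Nonincreasing $f$ are covered by passing to $f(1-x)$, which does not change $N$.
\end{enumerate}
\end{remark}

Theorem~\ref{th:cantor} follows quickly from the other results.

\begin{proof}[Proof of Theorem~\ref{th:cantor}]
If $f$ is constant, $\Sigma$ is an interval. If $f$ is onto, it is continuous with limits $-\infty$ and $+\infty$, and then $\Sigma=\RM$ by \cite{kach}; see also \cite{kps}. Suppose neither holds. Since $\Sigma$ is the support of the non-atomic measure $dN$, we only need to show that it contains no interval.

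If $f$ is semibounded with infinitely many values, Theorem~\ref{th:main} applies. Indeed, $N$ would be strictly increasing on an interval in $\Sigma$, so some gap would be collapsed. If $f$ has finitely many values, then $|\Sigma|=0$ by Theorem~\ref{th:measure}. In the remaining case $f$ is unbounded and has a jump in $(0,1)$. This is Proposition~\ref{prop:twosided}.
\end{proof}

\subsection{Main ideas}
We do not use periodic approximation. As in \cite{jm,ds}, we read $N$ as a rotation number, so that opening a gap means showing that the rotation number locks.

The projective action of the transfer matrix is monotone in the phase, except at the downward jump of $f$. However, the potential at a site has no effect on a solution vanishing there. Consider monotone maps of degree $k$ from the circle of phases to the projective line that pass through the Dirichlet direction at phase $0$. The cocycle takes such maps to monotone maps of degree $k$. A fixed point argument, with the energy as one of the unknowns, then gives an invariant one, and its degree determines the value of $N$.

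An invariant monotone section has finite variation, yet $f$ keeps adding variation to it. A distortion estimate shows that the section must therefore attract nearby orbits, and this locks the rotation number. The only exception occurs when all the growth of $f$ takes place at phases where the section is Dirichlet. This is how step functions acquire collapsed gaps.

The special role of the Dirichlet condition at the jump appears in the interlacing argument of \cite{js} and the gap filling of \cite{kps}. Our sections are analogous to the hull functions of Aubry--Mather theory \cite{mather}, and the distortion estimate is modelled on Denjoy's. For Theorem~\ref{th:measure} we count how often box eigenvalues cross a given energy, a device from \cite{jk1,jk2}.

\section{Monotone sections}\label{sec:sections}

Let $H_\Lambda(x)$ be the restriction of $H(x)$ to an integer interval $\Lambda$, and put $H_n=H_{[0,n-1]}$. Let $\cN(A,E)$ be the number of eigenvalues of a matrix $A$ in $(-\infty,E]$. We use the standard facts \cite{pf}, valid also for unbounded $f$, that $N$ is continuous, that $\Sigma$ is the support of $dN$, and that $n^{-1}\cN(H_n(x),E)\to N(E)$ for a.e.\ $x$.

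The reflection $n\mapsto-n$ shows that $N$ is unchanged when $\alpha$ is replaced by $-\alpha$. Combined with conjugation by $(-1)^n$, it shows that replacing $f(x)$ by $-f(1-x)$ turns $N(E)$ into $1-N(-E)$. So in Sections~\ref{sec:sections}--\ref{sec:collapsed} we may assume that $f$ is bounded from below, with $f(0)=f(0+)$, and consider only the label $-k$ with $k\geq1$. Put
\[
c=\lfloor k\alpha\rfloor,\qquad y=\{-k\alpha\}=1+c-k\alpha .
\]

For $v\in\RM$ and $j\in\ZM$ define
\[
g_v(j)=j+\tfrac12,\qquad g_v(\theta)=j+1+\tfrac1\pi\arctan(v-\cot\pi\theta)\quad\text{for } j<\theta<j+1 .
\]
Then $g_v(\theta)$ is smooth in $(v,\theta)$, and $g_v$ is an increasing diffeomorphism of $\RM$ commuting with integer translations. It lifts the projective action of the transfer matrix:
\begin{equation}\label{eq:lift}
\begin{pmatrix}-v&-1\\1&0\end{pmatrix}e(\theta)=g_v'(\theta)^{-1/2}\,e(g_v(\theta)),\qquad e(\theta)=\begin{pmatrix}\sin\pi\theta\\-\cos\pi\theta\end{pmatrix}.
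\end{equation}
With $m=-\cot\pi\theta$ we have
\begin{equation}\label{eq:der}
g_v'(\theta)=\frac{1+m^2}{1+(m+v)^2},\qquad \partial_vg_v(\theta)=\frac1{\pi(1+(m+v)^2)} .
\end{equation}
At the integers, which represent the Dirichlet direction, $g_v'=1$ and $\partial_vg_v=0$.

If $\theta_{n+1}=g_{f(x+n\alpha)-E}(\theta_n)$, then $\sin\pi\theta_n$ has the sign of a solution of the eigenvalue equation. By Sturm oscillation theory, $\theta_n-\theta_0$ equals the number of eigenvalues of $H_n(x)$ above $E$, up to a bounded error. Hence $\theta_n/n\to1-N(E)$ for a.e.\ $x$.

A \emph{section} is a locally bounded measurable function $w:\RM\to\RM$ with $w(x+1)=w(x)+k$. The cocycle acts on sections by
\[
(T_Ew)(x+\alpha)=g_{f(x)-E}(w(x))+c .
\]
The map $T_E$ preserves order, commutes with adding integers, and is nonincreasing in $E$. The previous paragraph gives
\begin{equation}\label{eq:rot}
\lim_{n\to\infty}\tfrac1n\,(T_E^nw-w)(x+n\alpha)=y-N(E)\qquad\text{for a.e. }x .
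\end{equation}
The next lemma is an immediate consequence.

\begin{lemma}\label{lem:comp}
If $T_Ew\geq w$ a.e., then $N(E)\le y$. If $T_Ew\le w$ a.e., then $N(E)\geq y$.
\end{lemma}

\begin{proposition}\label{prop:exist}
There are $E\in\RM$ and a nondecreasing right-continuous section $u$ with $0\le u\le k$ on $[0,1)$ and $T_Eu=u$. In particular $N(E)=y$.
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the set of sections whose restriction to $[0,1)$ is nondecreasing with values in $[0,k]$. By Helly's theorem it is a compact convex subset of $L^1(0,1)$.

For $u\in\mathcal M$, the function $x\mapsto g_{f(x)-E}(u(x))$ is nondecreasing on each $[j,j+1)$. On this interval its values lie between $kj+\frac12$ and $k(j+1)+\frac12$. So it is nondecreasing on all of $\RM$, and so is $T_Eu$.

For a nondecreasing section $w$, let $Pw\in\mathcal M$ be equal to $\min(k,\max(0,w))$ on $[0,1)$. The oscillation of $w$ on $[0,1)$ is at most $k$, so $w$ cannot take both negative values and values above $k$ there. Thus $w-Pw$ does not change sign. Put
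\[
\phi(u,E)=\int_0^1(T_Eu-PT_Eu)\,dx .
\]
Choose $R$ with $N(-R)<y<N(R)$, and let $\pi_R$ be the nearest point projection of $\RM$ onto $[-R,R]$. The map
\[
(u,E)\mapsto\bigl(PT_Eu,\ \pi_R(E+\phi(u,E))\bigr)
\]
takes $\mathcal M\times[-R,R]$ to itself. It is continuous by bounded convergence, since $|g_v(\theta)-\theta|\le\frac32$. By Schauder's theorem it has a fixed point $(u,E)$.

If $\phi(u,E)>0$, then $E=R$ and $T_Ru\geq PT_Ru=u$, contradicting Lemma~\ref{lem:comp}. If $\phi(u,E)<0$, then $E=-R$ and $T_{-R}u\le u$, again a contradiction. So $\phi(u,E)=0$ and $T_Eu=u$ a.e. For the right-continuous representative of $u$ both sides are right-continuous, so they agree everywhere.
\end{proof}

\section{Gaps}\label{sec:gaps}

Fix $(E,u)$ as in Proposition~\ref{prop:exist}. Write
\[
v(x)=f(x)-E,\qquad D(x)=g'_{v(x)}(u(x)),\qquad D_n(x)=\prod_{j=0}^{n-1}D(x+j\alpha).
\]
Let $\nu$ be the periodic measure with $\nu((x,x'])=u(x')-u(x)$, and put $\hat\nu(I)=\nu(I)+\#(I\cap\ZM)$. If $u$ is continuous, then $u(0)=0$, because $u(0-)\le0\le u(0)$.

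\begin{definition}
The section $u$ is \emph{degenerate} if it is a homeomorphism and $f$ is constant on each of the $k$ intervals $u^{-1}([j-1,j))$, $1\le j\le k$.
\end{definition}

We will show that the gap is open unless $u$ is degenerate. For unbounded $f$ the maps $g_{v(x)}$ have unbounded distortion, but a one-sided bound survives. Let $\ell=\lceil u(1-)\rceil\le k$.

\begin{lemma}\label{lem:dist}
There are $C,\delta>0$ such that for all $x\in[0,1)$,
\[
D(x)\le C,\qquad (\log g'_{v(x)})'\geq-C\quad\text{on }[u(x)-\delta,\ell].
\]
\end{lemma}

\begin{proof}
Both bounds are clear while $v(x)$ stays in a compact set. So let $f(1-)=\infty$ and let $x$ be close to $1$. Then $v=v(x)\geq0$, and $u(x)\geq\ell-1+2\delta$ for a fixed $\delta\in(0,\frac14)$. On $[\ell-1+\delta,\ell)$ we have $m\geq-M$ with $M=\cot\pi\delta>1$. By \eqref{eq:der}, $g_v'\le1+M^2$ there, and
\[
(\log g_v')'=2\pi(1+m^2)\bigl(\chi(m)-\chi(m+v)\bigr),\qquad\chi(t)=\frac t{1+t^2}.
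\]
This is nonnegative for $m\geq1$, since $\chi$ decreases on $[1,\infty)$. For $-M\le m\le1$ it is at least $-2\pi(1+M^2)$.
\end{proof}

The next estimate describes how the variation of $u$ is transported. For $I=(x,x']$ put
\[
s(I)=g_{v(x')}(u(x'))-g_{v(x)}(u(x'))\quad\text{if }I\cap\ZM=\emptyset,
\]
and $s(I)=0$ otherwise. Then $s(I)\geq0$.

\begin{lemma}\label{lem:key}
There is $C$ such that for every $I=(x,x']$ of length at most $\frac12$,
\begin{equation}\label{eq:key}
\nu(I+\alpha)\geq D(x)\,e^{-C\hat\nu(I)}\,\nu(I)+s(I).
\end{equation}
In particular $u$ is strictly increasing.
\end{lemma}

\begin{proof}
We may assume $x\in[0,1)$. If $x'<1$, then $u(x')\le\ell$, and invariance of $u$ gives
\[
\nu(I+\alpha)-s(I)=\int_{u(x)}^{u(x')}g'_{v(x)}\,d\theta\geq D(x)e^{-C\nu(I)}\nu(I)
\]
by Lemma~\ref{lem:dist}. If $x'\geq1$, then $u(x)\le\ell\le k\le u(x')$. Since $g_v(k)$ does not depend on $v$,
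\[
\nu(I+\alpha)=\int_{u(x)}^{\ell}g'_{v(x)}\,d\theta+(k-\ell)+\int_k^{u(x')}g'_{v(x')}\,d\theta .
\]
The first integral is at least $e^{-Ck}D(x)(\ell-u(x))$. The second is at least a positive constant times $u(x')-k$, because $f$ is bounded on $[0,\frac12]$. As $D$ is bounded, we get $\nu(I+\alpha)\geq c_0D(x)\nu(I)$ with $c_0>0$. Here $\hat\nu(I)\geq1$, so \eqref{eq:key} follows after enlarging $C$.

By \eqref{eq:key}, the support of $\nu$ is mapped into itself by $x\mapsto x+\alpha$. It is closed, periodic and nonempty, so it is all of $\RM$.
\end{proof}

\begin{proposition}\label{prop:neg}
If $u$ is not degenerate, then $-\infty\le\int_0^1\log D\,dx<0$.
\end{proposition}

\begin{proof}
The integral is defined because $D$ is bounded above.

\emph{Case 1: $u$ is continuous.} Then $u$ is a homeomorphism. As it is not degenerate, there are $0<x_1<x_2<1$ such that $f(x_1)<f(x_2)$ and $u$ takes no integer value on $[x_1,x_2]$. For small $\eta>0$ put $I_x=(x,x+\eta]$. By \eqref{eq:der}, there is $c_0>0$ independent of $\eta$ with $s(I_x)\geq c_0(f(x+\eta)-f(x))$ for $x\in[x_1-\eta,x_2]$. Hence
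\[
\int_0^1s(I_x)\,dx\geq c_0\Bigl(\int_{x_2}^{x_2+\eta}f-\int_{x_1-\eta}^{x_1}f\Bigr)\geq c_1\eta,\qquad c_1=c_0(f(x_2)-f(x_1)).
\]
The function $h(x)=\nu(I_x)$ is continuous, positive and periodic. From \eqref{eq:key} and $\log(1-t)\le-t$ we obtain
\[
\log D(x)\le\log h(x+\alpha)-\log h(x)+C\hat\nu(I_x)-\frac{s(I_x)}{\max h}.
\]
Integration gives
\[
\int_0^1\log D\,dx\le\eta\Bigl(C(k+1)-\frac{c_1}{\max h}\Bigr).
\]
Since $\max h\to0$ as $\eta\to0$, the right side is negative for small $\eta$.

\emph{Case 2: $u$ has a jump $a=\nu(\{x_0\})>0$.} Let $p_n/q_n$ be the convergents of $\alpha$ and $\eta_n=|q_n\alpha-p_n|$. Take a large $n$ with $q_n\alpha-p_n=\eta_n$, so that $q_{n+1}\alpha-p_{n+1}=-\eta_{n+1}$. Put
\[
Y=[x_0-\eta_n,x_0),\qquad Y'=[x_0-\eta_n-\eta_{n+1},\,x_0-\eta_n).
\]
The arcs $Y+j\alpha$ with $0\le j<q_{n+1}$ and $Y'+j\alpha$ with $0\le j<q_n$ form the usual dynamical partition of $\TM=\RM/\ZM$. Therefore
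\begin{equation}\label{eq:tower}
\int_0^1\log D\,dx=\int_Y\log D_{q_{n+1}}\,dx+\int_{Y'}\log D_{q_n}\,dx .
\end{equation}
For $x\in Y\cup Y'$ let $I=(x,x_0]$. Then $\nu(I)\geq a$ and $|I|<2\eta_n$. Since $\|j\alpha\|\geq\eta_n$ for $0<j<q_{n+1}$, the arcs $I+j\alpha$ with $0\le j<q_{n+1}$ cover each point of $\TM$ at most twice. Iterating \eqref{eq:key} thus gives
\[
D_r(x)\le C'\,\nu(I+r\alpha)\quad\text{for }r\le q_{n+1},\qquad C'=a^{-1}e^{2C(k+1)}.
\]
On $Y'$ we get $D_{q_n}\le C'k$, where $C'k\geq1$. For $x\in Y$, the arc $I+q_{n+1}\alpha$ lies in the open arc $(x_0-2\eta_n,x_0)$, whose $\nu$-measure $\epsilon_n$ tends to $0$. So $D_{q_{n+1}}\le C'\epsilon_n$ on $Y$. As $|Y'|<|Y|=\eta_n$, the right side of \eqref{eq:tower} is at most $\eta_n\log(C'^2k\epsilon_n)$. This is negative for large $n$.
\end{proof}

\begin{proposition}\label{prop:lock}
If $\int_0^1\log D\,dx<0$, then $N=y$ on $[E,E+\epsilon]$ for some $\epsilon>0$.
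\end{proposition}

\begin{proof}
For small $\tau>0$, the function $\log\max(D,\tau)$ has negative integral. It is bounded and has at most countably many discontinuities, so it is Riemann integrable and its Birkhoff averages converge uniformly. Hence $D_n(x)\le Ke^{-2\gamma n}$ for some $K,\gamma>0$ and all $x,n$. The periodic function
\[
b(x)=\sum_{n\geq0}e^{\gamma n}D_n(x-n\alpha)
\]
is therefore bounded, and $b(x+\alpha)=1+e^\gamma D(x)b(x)$.

Take $C,\delta$ from Lemma~\ref{lem:dist} and $\epsilon>0$ with $\epsilon\sup b\le\min(\delta,\gamma/C)$. Put $w=u-\epsilon b$. By that lemma, $g'_{v(x)}\le e^\gamma D(x)$ on $[w(x),u(x)]$. Since $0\le\partial_vg_v\le1$, for $E'=E+\epsilon$ we get
\[
(T_{E'}w)(x+\alpha)\geq u(x+\alpha)-\epsilon e^\gamma D(x)b(x)-\epsilon=w(x+\alpha).
\]
Lemma~\ref{lem:comp} gives $N(E')\le y=N(E)$, and $N$ is nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:simple} and \ref{th:main}]
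By Propositions~\ref{prop:neg} and \ref{prop:lock}, the gap is open unless $u$ is degenerate. If $u$ is degenerate, then $f$ takes at most $k$ values, so (a) fails. Moreover $u(\beta)\in\ZM$ at every discontinuity $\beta$ of $f$. Then $u(\beta+\alpha)=g_{v(\beta)}(u(\beta))+c\in\ZM+\frac12$, so $\beta+\alpha$ is not a discontinuity and (b) fails too.
\end{proof}

\section{Collapsed gaps}\label{sec:collapsed}

We first show that degeneracy is a true obstruction. Together with Section~\ref{sec:gaps}, this says that the gap is collapsed if and only if $u$ is degenerate.

\begin{proposition}\label{prop:collapsed}
If $T_Eu=u$ for a degenerate section $u$, then $N(E')\neq y$ for all $E'\neq E$.
\end{proposition}

\begin{proof}
Suppose $N(E')=y$ for some $E'>E$. The case $E'<E$ is the same, with inequalities between sections reversed and $u+1$ in place of $u-1$. Write $T=T_E$ and $T'=T_{E'}$.

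\emph{Step 1: a second invariant section.} Since $T'u\le u$, the sections $w_n=T'^nu$ decrease with $n$. We claim that $w_n\geq u-1$. Otherwise, by right-continuity, $w_n<u-1$ on some arc. Choose $r$ so that every orbit segment of length $r$ meets this arc. The inequality $w_n\le u-1$ persists along forward orbits, because $T'(u-1)\le u-1$. So $w_{n+r}\le u-1$ everywhere. Iterating and using \eqref{eq:rot} gives $y-N(E')\le-1/(n+r)$, a contradiction. Thus $w=\lim w_n$ satisfies $T'w=w$ and $u-1\le w\le u$.

Now $f$ is bounded, $\partial_vg_v$ vanishes only at integers, and $g_v$ maps integers to half-integers. By compactness there is $c_0>0$ with $T'^2\le T^2-c_0$ on all sections. This gives $w\le u-c_0$ and $T^2w\geq T^2(u-1)+c_0$. The maps $g_{f(x)-E}$ are uniformly Lipschitz, so $u-w$ is bounded away from both $0$ and $1$.

\emph{Step 2: an integral identity.} Put $\bar v=f\circ u^{-1}$. It is $k$-periodic and constant between consecutive integers. The map $F(\theta)=g_{\bar v(\theta)-E}(\theta)+c$ satisfies $F(u(x))=u(x+\alpha)$. It is a $C^1$ diffeomorphism, and $F'=1$ at the integers. Let
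\[
W=w\circ u^{-1},\qquad\Psi(\theta)=\cot\pi(\theta-W(\theta)).
\]
By Step 1, $\Psi$ is bounded and $k$-periodic. Also $W(F(\theta))=g_{\bar v(\theta)-E'}(W(\theta))+c$.

Taking determinants in \eqref{eq:lift} gives, for $g=g_v$,
\[
\sin\pi(g(\theta)-g(\vartheta))=\sqrt{g'(\theta)g'(\vartheta)}\,\sin\pi(\theta-\vartheta).
\]
The logarithmic derivative in $\theta$ is
\[
g'(\theta)\cot\pi(g(\theta)-g(\vartheta))=\cot\pi(\theta-\vartheta)+\tfrac1{2\pi}(\log g')'(\theta).
\]
Apply this at $\theta\notin\ZM$ with $g=g_{\bar v(\theta)-E}$ and $\vartheta=W(\theta)$. We have
\[
0<g(\theta)-g(W(\theta))\le F(\theta)-W(F(\theta))<1,
\]
with equality in the middle only if $W(\theta)\in\ZM$. Hence
\[
F'(\theta)\Psi(F(\theta))\le\Psi(\theta)+\tfrac1{2\pi}(\log F')'(\theta),
\]
with equality only if $W(\theta)\in\ZM$. Both sides have integral $\int_0^k\Psi$ over $[0,k]$. So $W(\theta)\in\ZM$ for a.e.\ $\theta$. But then $W(F(\theta))\in\ZM+\frac12$ for a.e.\ $\theta$, which is impossible since $F$ is a diffeomorphism.
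\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Let $\bar v$ be $k$-periodic and equal to $v_j$ on $[j-1,j)$, and put $F_E(\theta)=g_{\bar v(\theta)-E}(\theta)+c$. This lifts a diffeomorphism of $\RM/k\ZM$ with Lipschitz derivative. (For $k=2$ it comes from the piecewise linear plane maps studied by Lagarias and Rains \cite{lr}.)

The translation number $\lim F_E^n(0)/n$ is continuous in $E$. Since $g_{-2}(\frac34)=\frac34$ and $g_2(\frac14)=\frac54$, it is at most $c$ for large $E$ and at least $c+1$ for large $-E$. So it equals $k\alpha$ for some $E$. By Denjoy's theorem there is an increasing homeomorphism $u$ with
\[
u(0)=0,\qquad u(x+1)=u(x)+k,\qquad F_E(u(x))=u(x+\alpha).
\]
Put $\beta_j=u^{-1}(j)$ and $f=\bar v\circ u$. Then $u$ is a degenerate invariant section for $f$, and Proposition~\ref{prop:collapsed} applies.
\end{proof}

\section{Measure of the spectrum}\label{sec:measure}

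In this section $f$ may be unbounded on both sides. Let
\[
L_R(E)=\int\log\min(|E-t|,R)\,dN(t),\qquad L(E)=\lim_{R\to\infty}L_R(E).
\]
The functions $L_R$ are locally integrable and increase with $R$. We need the following known fact:
\begin{equation}\label{eq:pos}
\begin{gathered}
\text{if $f$ is unbounded, or is nonconstant with finitely many discontinuities,}\\
\text{then $L(E)>0$ for a.e.\ $E$.}
\end{gathered}
\end{equation}
When $\log(1+|f|)$ is integrable, $L$ is the Lyapunov exponent by the Thouless formula. Then \eqref{eq:pos} is the theorem of Damanik and Killip \cite{dk} for bounded $f$. For unbounded $f$ it follows from Simon and Spencer \cite{ss} together with Kotani theory \cite{pf}; compare \cite{jk2}. When $\log(1+|f|)$ is not integrable, $L=+\infty$ a.e., because $|N^{-1}-f|\le2$ a.e.\ by the min-max principle.

We also note that
\begin{equation}\label{eq:unif}
n^{-1}\cN(H_n(x),E)\to N(E)\quad\text{uniformly in }x .
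\end{equation}
Indeed, cutting the box into boxes of a fixed length $m$ changes the count by at most $2n/m+m$. The function $x\mapsto\cN(H_m(x),E)$ is piecewise monotone, so its Birkhoff averages converge uniformly.

\subsection{Counting crossings}
Fix a finite set $B\subset\TM$ containing $0$, and let $q$ run through the continued fraction denominators of $\alpha$. Cut $\TM$ at the points of $B-j\alpha$ for $0\le j<q$, and at the multiples of $1/(2q)$. The resulting open arcs are called \emph{cells}. There are $O(q)$ cells. Since $\|j\alpha\|>1/(2q)$ for $0<j<q$, a cell contains at most one point of any orbit segment of length $q$.

For $\Lambda\subset[0,q-1]$, the ordered eigenvalues $\lambda_i^\Lambda(x)$ of $H_\Lambda(x)$ are nondecreasing on each cell $S=(x_-,x_+)$. Denote their one-sided limits at the endpoints by $\lambda_i^\Lambda(S,\pm)\in[-\infty,\infty]$. A \emph{crossing of $E$} is a pair $(S,i)$ with
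\[
\lambda_i^\Lambda(S,-)<E<\lambda_i^\Lambda(S,+).
\]
Let $Z_\Lambda(E)$ be the number of crossings, and put $Z_q=Z_{[0,q-1]}$.

\begin{lemma}\label{lem:count}
$Z_\Lambda(E)\le|\Lambda|$.
\end{lemma}

\begin{proof}
Follow $\cN(H_\Lambda(x),E)$ once around the circle. It is nonincreasing on cells and loses at least one for each crossing. Let $x<x'$ lie close to a cut point, on opposite sides of it. The matrix $H_\Lambda(x')-H_\Lambda(x)$ is diagonal with nonnegative entries, except for the $j$-th entry when the cut point is $-j\alpha$. So the count can rise only at the $|\Lambda|$ points $-j\alpha$ with $j\in\Lambda$, and by at most one at each.
\end{proof}

On the spectrum this bound is asymptotically attained.

\begin{proposition}\label{prop:full}
If $L>0$ a.e., then $\int_{\Sigma\cap K}(q-Z_q)\,dE=o(q)$ for every compact interval $K$.
\end{proposition}

\begin{proof}
Since $0\le q-Z_q\le q$, it is enough to prove this with $\Sigma\cap K$ replaced by $K'=\{E\in\Sigma\cap K:L_R(E)\geq2\tau\}$, for fixed $R,\tau>0$. Let $p=\lfloor\sqrt q\rfloor$, and call $[0,p-1]$ and $[q-p,q-1]$ the \emph{end boxes}. For an end box $\Lambda$ and a cell $S$ put
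\[
F_S^\Lambda(E)=\frac1p\sum_{i=1}^p\ \min_\pm\ \log\min\bigl(|E-\lambda_i^\Lambda(S,\pm)|,R\bigr).
\]
If $\Lambda$ has no crossing of $E$ in $S$, then $|\det(H_\Lambda(x)-E)|\geq e^{pF_S^\Lambda(E)}$ for all $x\in S$.

By \eqref{eq:unif}, for all but countably many $z\in(0,1)$ we have $\lambda^\Lambda_{\lceil zp\rceil}(x)\to N^{-1}(z)$ uniformly in $x$. The map $\lambda\mapsto\log\min(|\cdot-\lambda|,R)$ is continuous from $[-\infty,\infty]$ to $L^1(K)$. Bounded convergence in $z$ gives
\begin{equation}\label{eq:L1}
\max_{S,\Lambda}\|F_S^\Lambda-L_R\|_{L^1(K)}\to0 .
\end{equation}

Call a cell $S$ \emph{bad} for $E$ if one of the following holds:
\begin{enumerate}
\item[(i)] the box $[0,q-1]$ has a crossing of $E$ in $S$;
\item[(ii)] some $\lambda_i^{[0,q-1]}(S,\pm)$ is within $q^{-2}$ of $E$;
\item[(iii)] an end box has a crossing of $E$ in $S$;
\item[(iv)] $F_S^\Lambda(E)<\tau$ for an end box $\Lambda$.
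\end{enumerate}
There are at most $Z_q(E)$ cells of type (i), and at most $2p$ of type (iii) by Lemma~\ref{lem:count}. The number of cells of type (ii) has integral $O(1)$. By \eqref{eq:L1}, the number of type (iv) has integral $o(q)$ over $K'$. It therefore suffices to show that, for $q$ large depending only on $\tau$, every $E\in\Sigma$ has at least $q-2p$ bad cells.

Suppose $E$ has fewer. Take $x$ with $\sigma(H(x))=\Sigma$ whose orbit avoids the cut points. For each $n\in\ZM$ there are $q-2p$ boxes $[l,r]$ of length $q$ with $l+p\le n\le r-p$. Their phases $x+l\alpha$ lie in distinct cells, so one of these cells is not bad. For that box, $G=(H_{[l,r]}(x)-E)^{-1}$ satisfies $\|G\|\le q^2$. On $[l,n]$ the function $G(\cdot,n)$ is a multiple of the solution vanishing at $l-1$. Hence
\[
|G(l,n)|=\frac{|G(l+p,n)|}{|\det(H_{[l,l+p-1]}(x)-E)|}\le q^2e^{-\tau p},
\]
and the same bound holds for $G(r,n)$. For finitely supported $\psi$, with norms taken in $\ell^2([n-q,n+q])$, this gives
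\[
|\psi(n)|\le q^2\|(H(x)-E)\psi\|+2q^2e^{-\tau p}\|\psi\| .
\]
Taking the $\ell^2$ norm in $n$, we obtain in $\ell^2(\ZM)$
\[
\|\psi\|\le q^2\sqrt{2q+1}\,\bigl(\|(H(x)-E)\psi\|+2e^{-\tau p}\|\psi\|\bigr).
\]
For large $q$ the last term can be absorbed. Finitely supported vectors form a core, so $E\notin\sigma(H(x))=\Sigma$.
\end{proof}

\begin{remark}\label{rem:step}
Let $f$ be any nonconstant step function, not necessarily monotone, and let $B$ contain its discontinuities. Then all box matrices are constant on cells, so $Z_\Lambda=0$. Also \eqref{eq:pos} and \eqref{eq:unif} still hold. The same proof gives $|\Sigma|=0$ for every irrational $\alpha$.
\end{remark}

\subsection{Proof of Theorem~\ref{th:measure}}
Let $B$ be the set of discontinuities of the periodic function $f$, so that the eigenvalues are continuous on cells. Put $\omega=\int\mu_x\,df_c(x)$. For a polynomial $\varphi=\Phi'$, the chain rule gives
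\[
\int\varphi Z_q\,dE=\sum_S\operatorname{tr}\Phi(H_q(x))\Big|_{x_-}^{x_+}=\sum_{j=0}^{q-1}\int_\TM\langle\delta_j,\varphi(H_q(x))\delta_j\rangle\,df_c(x+j\alpha).
\]
If $j$ is farther than $\deg\varphi$ from both ends of the box, the $j$-th term equals $\int\varphi\,d\omega$. All these measures live on a fixed compact interval, so $q^{-1}Z_q\,dE\to\omega$ weakly.

By Lemma~\ref{lem:count}, $\omega\le dE$. By right-continuity, every $H(x)$ is a strong limit of operators with spectrum $\Sigma$, so $\omega$ is supported on $\Sigma$. Thus $\omega\le\mathbf 1_\Sigma\,dE$. Proposition~\ref{prop:full} and \eqref{eq:pos} give the reverse inequality. Comparing total masses gives the formula for $|\Sigma|$. \qed

\subsection{Unbounded potentials with a jump}
The following proposition completes the proof of Theorem~\ref{th:cantor}.

\begin{proposition}\label{prop:twosided}
If $f$ is nondecreasing, unbounded, and has a jump at some $\beta\in(0,1)$, then $\Sigma$ contains no interval.
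\end{proposition}

\begin{proof}
Take $B=\{0,\beta\}$ and $\Delta=f(\beta)-f(\beta-)$. Let $\Pi_j$ be the projection onto $\delta_j$. For $0\le j<q$ put
\[
X_j(E)=\lim_{x\downarrow\beta-j\alpha}\bigl[\cN(H_q(x)-\Delta\Pi_j,E)-\cN(H_q(x),E)\bigr]\in\{0,1\}.
\]
In the proof of Lemma~\ref{lem:count}, at the cut point $\beta-j\alpha$, the sign property of $H_q(x')-H_q(x)$ survives the subtraction of $\Delta\Pi_j$. So the count loses an additional $X_j$ there, and $Z_q+\sum_jX_j\le q$.

Suppose that $\Sigma$ contains a bounded open interval $J$. Let $\varphi$ be continuous, positive on $J$ and zero elsewhere. By Proposition~\ref{prop:full} and \eqref{eq:pos},
\begin{equation}\label{eq:X}
\frac1q\sum_{j=0}^{q-1}\int\varphi X_j\,dE\to0 .
\end{equation}
On the other hand, differentiating the trace of a primitive of $\varphi$ gives
\[
\int\varphi X_j\,dE=\lim_{x\downarrow\beta-j\alpha}\int_0^\Delta\langle\delta_j,\varphi(H_q(x)-t\Pi_j)\delta_j\rangle\,dt .
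\]
Let $V(n)=f((\beta+n\alpha)+)$. This is infinite for at most one $n\neq0$, which we read as a Dirichlet condition at $n$. Let $m_\pm(z)$ be the Weyl functions of $V$ on the half-lines $\pm n\geq1$. Let $\mu^t$ be the measure with Borel transform
\[
G_t(z)=\bigl(V(0)-t-z-m_+(z)-m_-(z)\bigr)^{-1}.
\]
The Weyl functions of the finite boxes are truncations of the continued fractions for $m_\pm$, so they converge to $m_\pm$. Hence $\int\varphi X_j\,dE\to\int_0^\Delta\int\varphi\,d\mu^t\,dt$ as $j,q-j\to\infty$. By \eqref{eq:X}, $\mu^t(J)=0$ for some $t$.

Then $G_t$ is analytic across $J$, so $m_++m_-$ is meromorphic across $J$. The positive measures representing $m_+$ and $m_-$ thus have discrete support in $J$. On at least one of the half-lines $V$ is finite, and there this support is the spectrum of the half-line operator. That spectrum contains $\Sigma$, because half-orbits are dense and so finitely supported trial vectors for a generic $H(x)$ can be moved to the half-line. This contradicts $J\subset\Sigma$.
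\end{proof}

\end{document}
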